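# The Barker–Larman conjecture on symmetric sections, and caustics of projective billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L\subset\operatorname{int}K$ be convex bodies in $\mathbb R^n$, $n\ge3$. We prove that if every supporting hyperplane of $L$ cuts $K$ in a centrally symmetric set, then $K$ is an ellipsoid. This is the Barker–Larman conjecture, with no regularity assumptions. We also prove that nondegenerate caustics of projective billiards in dimension $n\ge3$ are quadrics, answering questions of Glutsyuk–Tabachnikov and Fierobe, and that two distinct caustics force the mirror to be a quadric. Every convex caustic in a strictly convex $C^1$ table is an ellipsoid. This last statement fails for a simplex.

## 1. Introduction

A *projective billiard* [T] is a hypersurface $S\subset\mathbb R^n$ with a field of transverse lines $\Lambda_y$. Lines through $y\in S$ are reflected by the affine involution $R_y$ that fixes $T_yS$ pointwise and reverses $\Lambda_y$. Euclidean, spherical, hyperbolic and pseudo-Euclidean billiards are special cases.

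If such a billiard has a caustic, the tangent cone to the caustic from each point of $S$ is symmetric. Polarity turns tangent cones into sections. Thus the question behind the rigidity of caustics is whether an $(n-1)$-parameter family of symmetric cones, or of symmetric sections, forces a quadric. We settle two open forms of this question.

### Previous results

**Sections.** Barker and Larman [BL] conjectured Theorem A below; see also [GJMV, M]. It is distinct from their problem on volumes of sections. The following results were known.

- Olovjanischnikoff [O] proved it when the centre of each section lies in $L$.
- Bianchi and Gruber [BG] proved it when the sections are ellipsoids.
- The false centre theorem of Aitchison–Petty–Rogers [APR] and Larman [La] is the analogue in which $L$ is a point that is not a centre of $K$.
- Morales-Amaya [M] proved it when $K$ is strictly convex and centrally symmetric, and $L$ is a ball that misses the centre and is not too close to $\partial K$.

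**Caustics.** For Euclidean billiards with $n\ge3$, Berger [Be] proved locally that only quadrics have caustics, and Gruber [Gr] treated general convex bodies. Glutsyuk [Gl] extended Berger's theorem to spaces of constant curvature. Following a discussion with Tabachnikov, he asked whether caustics of all projective billiards are quadrics [Gl, §5, Problem 1].

Fierobe [F] treated pseudo-Euclidean billiards. For projective billiards he related quadric caustics to a condition on $\Lambda$ that he calls $L$-symmetry. He asked whether a caustic can exist without this condition, and whether the condition and a quadric caustic force $S$ to be a quadric.

### New results

Throughout, $n\ge3$, and convex bodies are compact with nonempty interior.

**Theorem A.** *Let $K,L\subset\mathbb R^n$ be convex bodies with $L\subset\operatorname{int}K$. If $K\cap H$ is centrally symmetric for every supporting hyperplane $H$ of $L$, then $K$ is an ellipsoid.*

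For the next theorem, let $(S,\Lambda)$ be a $C^\infty$ germ of a projective billiard at $y_0$, with nondegenerate second fundamental form of any signature. A *local caustic* is a pair of $C^\infty$ hypersurface germs $U_\pm$ at points $a_\pm\notin T_{y_0}S$, with nondegenerate second fundamental forms, such that:

- the lines $y_0a_\pm$ are exchanged by $R_{y_0}$ and are tangent to $U_\pm$ in non-asymptotic directions (a generic condition);
- every nearby tangent line of $U_+$ is reflected to a tangent line of $U_-$.

**Theorem B.** *A local caustic lies in a single nondegenerate quadric $\mathcal Q$, and $\Lambda_y$ passes through the pole of $T_yS$ with respect to $\mathcal Q$. If $(S,\Lambda)$ has local caustics in two different quadrics, then $S$ lies in a quadric of the dual pencil that they span.*

Conversely, take any nondegenerate quadric $\mathcal Q$ and any $S$ having no tangent hyperplane in common with it. Let $\Lambda_y$ join $y$ to the pole of $T_yS$. The projective involution fixing this pole and every point of $T_yS$ preserves $\mathcal Q$, and acts on lines through $y$ as $R_y$. So $\mathcal Q$ is a caustic. Theorem B is therefore a classification, and both of Fierobe's questions have negative answers.

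A convex body $\Gamma$ in the interior of a table is a *convex caustic* if its tangent lines are reflected to tangent lines.

**Theorem C.** *Let $\mathcal T$ be a strictly convex body with $C^1$ boundary, equipped with an arbitrary transverse line field. Every convex caustic of $\mathcal T$ is an ellipsoid.*

**Proposition D.** *There is a projective billiard in a simplex with a convex caustic $\Gamma$ that is not an ellipsoid. Every tangent cone to $\Gamma$ from the boundary of the simplex has a bounded centrally symmetric section.*

Bianchi and Gruber conjectured that a body which looks symmetric from a surrounding surface is an ellipsoid; see [JMM, §3.2]. Proposition D shows that, with symmetry understood in the affine sense, this requires a hypothesis on the surface.

### Method

Theorem A has no local version. For any function $G$, the section of the surface $|X|^2=G(z^2)+z$ by the plane $z=b\cdot X-|b|^2/2$ is symmetric about $X=b/2$. All these planes are tangent to a paraboloid.

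Our proof uses a global monotone quantity. Measure how far a section is from an ellipse by the largest angle between a radius and a normal, minimized over all Euclidean structures. We show that, in a suitable region, this quantity cannot decrease when the plane moves so as to cut off a smaller cap. An extremal argument then shows that it vanishes.

Differentiating the symmetry condition is in the spirit of [Be, F]. Lemma 5 uses the standard techniques of Stampacchia truncation and DiPerna–Lions mollification. General facts about convex bodies can be found in [S].

## 2. The geometry of symmetric sections

It suffices to prove Theorem A for $n=3$. Indeed, if $\pi$ is a linear map onto $\mathbb R^3$, then $\pi K\cap H=\pi(K\cap\pi^{-1}H)$, so $\pi K$ and $\pi L$ satisfy the hypothesis. If every $\pi K$ is an ellipsoid, the odd part of the support function of $K$ is linear, and the square of its even part satisfies the parallelogram law. Then $K$ is an ellipsoid.

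In §§2–4 we take $n=3$. Let $h$ be the support function of $L$. For $u\ne0$ put
$$H_u=\{P:u\cdot P=h(u)\},\qquad K_u=K\cap H_u,\qquad V(u)=\operatorname{vol}\{P\in K:u\cdot P\ge h(u)\}.$$
Let $C(u)$ be the centre of $K_u$. Each $H_u$ passes through the centre of a ball of fixed radius contained in $K$. Hence $K_u$, in the Hausdorff metric, and $C(u)$ are Lipschitz functions of $u\in S^2$. The letter $A$ denotes positive constants that may change from line to line.

For distinct unit vectors $u,u'$,
$$\operatorname{dist}(H_u\cap H_{u'},L)\to0\quad\text{uniformly as }|u-u'|\to0.\tag{1}$$
To see this, join a point of $L\cap H_u$ to a point of $L\cap H_{u'}$. The segment contains a point $Z$ with $(u'-u)\cdot Z=h(u')-h(u)$. This point is within $O(|u-u'|)$ of $H_u$, and $u'-u$ is almost orthogonal to $u$. So $Z$ is close to $H_u\cap H_{u'}$.

**Lemma 1.** *$K$ is strictly convex.*

*Proof.* Suppose a segment $I\subset\partial K$ with direction $e$ lies in the supporting plane with outer normal $\nu$. Let $H_{u_0}\supset I$. We claim that $I^*=2C(u_0)-I$ lies in the supporting plane with outer normal $-\nu$.

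Let $P$ be the midpoint of $I$. The unit vectors $u$ with $P\in H_u$ form a closed curve. Choose $u_j\to u_0$ on it, with $u_j\ne u_0$. The lines $H_{u_j}\cap H_{u_0}$ pass through $P$ and approach $L$ by (1), whereas the line containing $I$ misses $L$. Hence
$$|u_j-u_0|\le A|u_j\cdot e|.$$

By symmetry, $P_j=2C(u_j)-P$ minimizes $\nu$ on $K_{u_j}$. So $K$ has an outer normal $\nu_j=-\nu+\lambda_ju_j$ at $P_j$. The $\lambda_j$ are bounded, since $K$ extends a fixed distance on both sides of $H_{u_j}$. Passing to a subsequence, $\nu_j$ converges to an outer normal $\nu_\infty$ at the midpoint $P_0$ of $I^*$. Since $P_0\pm\delta e\in K$ for some $\delta>0$,
$$\delta|\lambda_j|\,|u_j\cdot e|=\delta|\nu_j\cdot e|\le\nu_j\cdot(P_j-P_0)\le(\nu_j-\nu_\infty)\cdot(P_j-P_0)=o(|u_j-u_0|).$$
Thus $\lambda_j\to0$, which proves the claim.

Now let $\pi$ be the projection along $e$. The two supporting planes become parallel lines $\ell,\ell^*$, which we orient in the same way. The body $\pi L$ lies strictly between them. Let $F\subset\ell$ and $F^*\subset\ell^*$ be the compact sets of points whose fibres in $K$ have length at least $|I|$. By the claim, a tangent line of $\pi L$ meets $F$ if and only if it meets $F^*$.

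The shadow of $\pi L$ on $\ell^*$ from $s\in\ell$ is an interval $[T_-(s),T_+(s)]$, where $T_-<T_+$ are decreasing bijections from $\ell$ to $\ell^*$. We have shown that $T_-(F)=F^*=T_+(F)$. Hence $T_-(\min F)=\max F^*=T_+(\min F)$, a contradiction. ∎

### The first variation

The *chart at $u_0\in S^2$* consists of orthogonal coordinates $(X,z)\in\mathbb R^2\times\mathbb R$ with $u_0=(0,0,1)$, and the parametrization $u=(\alpha,1)$. We write $h(\alpha)$ and $V(\alpha)$, so that $H_u=\{z+\alpha\cdot X=h(\alpha)\}$.

Let $B_\alpha$ be the projection of $K_u$ to the $X$-plane, and let $c(\alpha)$ be its centre. Let $N(\alpha,\cdot)$ be the norm with unit ball $B_\alpha-c(\alpha)$. The functions $c$ and $N$ are locally Lipschitz, and $h$ is convex.

Call $\alpha$ *regular* if $h$ and $c$ are differentiable at $\alpha$, and $K$ has a unique supporting plane at almost every point of the curve $\partial K_u$. Almost every $\alpha$ is regular. Indeed, the singular points of $\partial K$ form a set of $\sigma$-finite length [S, §2.2]. Two distinct curves $\partial K_u$ share at most two points, so only countably many of them meet this set in positive length.

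For regular $\alpha$ put
$$p=\nabla h(\alpha),\qquad q=p-c.$$
The point $p$ is the projection of the contact point $L\cap H_u$. Since $L\subset\operatorname{int}K$, we have $N(\alpha,q)\le1-\eta$ with a locally uniform $\eta>0$.

The volume of $K\cap\{z+\alpha\cdot X\ge s\}$ is a $C^1$ function of $(\alpha,s)$. At $s=h(\alpha)$ its derivatives are $|B_\alpha|c$ and $-|B_\alpha|$. Therefore
$$\nabla V=-|B_\alpha|\,q.\tag{2}$$

For almost every $x$ with $N(\alpha,x)=1$, the supporting half-space of $K$ at the point of $K_u$ over $c+x$ has the form
$$\xi\cdot(X-c)+\phi(x)\,\bigl(z+\alpha\cdot X-h(\alpha)\bigr)\le1,\qquad \xi=\nabla_xN(\alpha,x).\tag{3}$$
Both $\xi$ and $\phi$ are locally uniformly bounded. Implicit differentiation of the equation of $\partial K$ gives
$$\nabla_\alpha N=(Dc)^{\mathsf T}\xi+\phi(x)(q-x).$$
Write $\phi=\psi+\omega$, with $\psi$ even and $\omega$ odd in $x$. Since $N$ is even and $\xi$ is odd, we obtain
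$$(Dc)^{\mathsf T}\xi=\psi x-\omega q,\qquad\qquad\nabla_\alpha N=\psi q-\omega x.\tag{4}$$

**Lemma 2.** *Let $\alpha$ be regular, let $b\ne0$ be orthogonal to $q$, and put $v=Dc\,b$. Then*
$$\psi(x)\,b\cdot x=\xi\cdot v.\tag{5}$$
*If $v\ne0$, the curve $N=1$ has a unique tangent, parallel to $v$, at the two points where $b\cdot x=0$. In all cases, $\psi\ge0$ a.e. or $\psi\le0$ a.e.*

*Proof.* Equation (5) follows from (4). If $v=0$, then $\psi=0$ a.e. If $v\neq0$, boundedness of $\psi$ shows that both one-sided tangents at the two points are parallel to $v$. By convexity, $\xi\cdot v$ is then nonnegative on one arc between these points and nonpositive on the other. The same is true of $b\cdot x$. ∎

**Lemma 3.** *There is a nonempty connected open set $\Omega\subset S^2$ with the following properties.*

1. *In the chart at any $u_0\in\Omega$, for all regular $\alpha$ near $0$, we have $\psi\ge0$ a.e., and $\|\psi\|_\infty$ is bounded below by a positive constant.*
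2. *Either $\Omega=S^2$, or the origin can be chosen in $\operatorname{int}K$ so that $\Omega=\{h>0\}$. In the second case, $C=0$ and $V$ equals a constant $V_0$ on $\{h=0\}$.*

*Proof.* By Lemma 1, $K$ has a unique longest chord $I_w$ in each direction $w$. It depends continuously on $w$. Let $m(w)$ be its midpoint. For $w\perp u$ put
$$\sigma(u,w)=h(u)-u\cdot m(w),$$
and let $k(u,w)$ be the ratio of $|I_w|$ to the length of the parallel central chord of $K_u$. By uniqueness, $\sigma=0$ implies $m(w)=C(u)$, and $\sigma\ne0$ implies $k>1$.

Let $\alpha$ be regular, and let $w$ be the direction of the central chord over $[c-x,c+x]$. Substitute one endpoint of $I_w$ into (3) for $x$, and the other into (3) for $-x$. Adding the two inequalities gives
$$\psi(x)\,\sigma(u,w)\ge k(u,w)-1.\tag{6}$$
By Lemma 2 and continuity, $\sigma(u,\cdot)$ cannot take both signs, for any $u$. So the open sets $\Omega_+$ and $\Omega_-$, on which it takes some positive or some negative value respectively, are disjoint. The set $\Omega_+$ is nonempty because $\sigma(u,w)+\sigma(-u,w)>0$. Property 1 holds on $\Omega_+$ by (6) and Lemma 2.

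If $\Omega_+=S^2$, we are done. Otherwise, connectedness of $S^2$ gives a $u_*$ with $\sigma(u_*,\cdot)\equiv0$. Put the origin at $C(u_*)$, so that $m(w)=0$ for all $w\perp u_*$. Given any $u$, choose $w$ orthogonal to both $u$ and $u_*$. Then $\sigma(u,w)=h(u)$. It follows that $\Omega:=\{h>0\}$ lies in $\Omega_+$, and that $C=0$ on $\{h=0\}$.

The cone $\{h\le0\}$ is convex and contains no line, so $\Omega$ is nonempty and connected. The set $\{h=0\}$ is either this cone or its boundary, so its trace on $S^2$ is connected by Lipschitz arcs. Along such an arc the plane turns about the origin, which is the centroid of its section. By the volume derivatives preceding (2), $V$ is constant along the arc. ∎

Let $J$ denote rotation by $\pi/2$ in $\mathbb R^2$.

**Lemma 4.** *If $K_{u_0}$ is not an ellipse, then in the chart at $u_0$ we have $|Dc|\le A|q|$ for all regular $\alpha$ near $0$.*

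*Proof.* Otherwise there are regular $\alpha_j\to0$ with $|q|/|Dc|\to0$ and $Dc/|Dc|\to T\ne0$. By (4),
$$\xi\cdot Dc\,Jx=-\omega\,q\cdot Jx.$$
Divide by $|Dc|$ and use convergence of gradients of convex functions. This gives $\nabla_xN(0,x)\cdot TJx=0$ almost everywhere. So the nontrivial group $e^{tTJ}$ preserves the norm $N(0,\cdot)$. A nontrivial bounded one-parameter subgroup of $GL_2(\mathbb R)$ is conjugate to the rotation group. Hence $B_0$ is an ellipse, a contradiction. ∎

## 3. A monotone measure of non-ellipticity

Let $B$ be an origin-symmetric planar convex body with polar equation $r=e^{f(\theta)}$. Define
$$\tau(B)=\|f'\|_\infty,\qquad E(B)=\inf_{M\in GL_2(\mathbb R)}\tau(M^{-1}B).$$
The function $\tau$ is lower semicontinuous, being a Lipschitz constant. It is also upper semicontinuous, being the maximum, over boundary points $x$ and outer normals at $x$, of the tangent of the angle between them.

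We have $\log(\max r/\min r)\le\pi\tau$. So, after normalizing $|\det M|=1$, the infimum is attained in a compact set that can be chosen locally uniformly in $B$. Thus $E$ is a continuous affine invariant which vanishes exactly on ellipses. Write $E(u)$ for its value on $K_u$.

The next lemma is the key estimate.

**Lemma 5.** *Let $f(t,\theta)$ be Lipschitz on $[0,T]\times\mathbb R/\pi\mathbb Z$, with each curve $r=e^{f(t,\cdot)}$ convex. Put $g=f_\theta$, and fix $A_0,\eta>0$.*

*Suppose that for almost every $t$, either $f_t=0$ a.e., or there are numbers $\kappa\in(0,A_0]$, $\varepsilon\in(0,A_0]$, $\theta_0$ and $g_0$, depending on $t$, with the following properties. With $s=\theta-\theta_0$ and $\rho=\varepsilon^2/r^2$, we have $g-g_0=O(s)$ as $s\to0$ (the constant may depend on $t$), and for almost every $\theta$,*
$$f_t=\kappa(\rho-1)\bigl[1+g_0^2-(g-g_0)(\cot s-g_0)\bigr],\tag{7}$$
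$$\rho\,(\cos s+g\sin s)^2\le1-\eta.\tag{8}$$
*Then $\|g(T,\cdot)\|_\infty\le\|g(0,\cdot)\|_\infty$.*

*Proof.* Put
$$k=\|g(0,\cdot)\|_\infty,\qquad\Phi(y)=\tfrac12(|y|-k)_+^2,\qquad\mathcal E(t)=\int_0^\pi\Phi(g)\,d\theta.$$
Then $\mathcal E(0)=0$, and we must show that $\mathcal E(T)=0$.

*Step 1: differentiating $\mathcal E$.* The function $g$ is bounded. Its variation in $\theta$ is uniformly bounded, because the normal angle $\theta-\arctan g$ is monotone. Let a subscript $\delta$ denote mollification in $\theta$, and put $\mathcal E_\delta=\int\Phi(g_\delta)$. Then $\mathcal E_\delta$ is Lipschitz, and
$$\mathcal E_\delta'=-\int(f_t)_\delta\,\partial_\theta\Phi'(g_\delta)\,d\theta\tag{9}$$
is bounded independently of $t$ and $\delta$. It vanishes at times when $f_t=0$ a.e.

Fix a time at which (7) holds. Set
$$a=(\rho-1)(\cot s-g_0),\qquad\Psi(y)=\Phi'(y)(y-g_0)-\Phi(y)+\Phi(g_0).$$
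Then $0\le\Psi(y)\le\frac12(y-g_0)^2$, and $\partial_\theta\Psi(g_\delta)=(g_\delta-g_0)\,\partial_\theta\Phi'(g_\delta)$.

For $\delta<\gamma$, the contribution of $|s|<\gamma$ to (9) is at most a constant times the variation of $g$ on $|s|\le2\gamma$. This tends to zero with $\gamma$, since $g$ has no jump at $s=0$.

On $[\gamma,\pi-\gamma]$, the right side of (7) is affine in $g$ with continuous coefficients. So $(f_t)_\delta$ differs uniformly by $o(1)$ from the same expression with $g_\delta$ in place of $g$. The contribution of this interval to (9) is therefore
$$-\kappa\int_\gamma^{\pi-\gamma}\Bigl[(1+g_0^2)(\rho-1)\,\partial_\theta\Phi'(g_\delta)-a\,\partial_\theta\Psi(g_\delta)\Bigr]ds+o(1).$$
Integrate by parts, let $\delta\to0$, and then let $\gamma\to0$ so that $s=\pm\gamma$ are continuity points of $g$. The boundary terms from $(\rho-1)\Phi'(g)$ cancel in the limit by periodicity. Those from $a\Psi(g)$ are $O(\gamma)$. Since $\rho_\theta=-2\rho g$, we obtain
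$$\lim_{\delta\to0}\mathcal E_\delta'=-\kappa\int_0^\pi R\,ds,\qquad R=2\rho(1+g_0^2)\,g\,\Phi'(g)+a_\theta\Psi(g).\tag{10}$$

*Step 2: a lower bound for $R$.* Direct differentiation gives
$$a_\theta=\frac{1-\rho}{\sin^2s}-2\rho g(\cot s-g_0)=\frac{1-\rho(\cos s+g\sin s)^2}{\sin^2s}+\rho\,(g^2+2gg_0-1).$$
By (8), $R\ge\eta\Psi(g)/\sin^2s+\rho Z$, where
$$Z=2(1+g_0^2)\,g\,\Phi'(g)+(g^2+2gg_0-1)\Psi(g).$$

Put $\chi=(|g|-k)_+$, $\chi_0=(|g_0|-k)_+$ and $d=\chi-\chi_0$. Both $\Psi(g)$ and $Z$ are unchanged when $g$ and $g_0$ change sign together. To estimate them at a given point we may therefore assume $g\ge0$. Then
$$\Phi'(g)=\chi,\qquad\Psi(g)=\chi(g-g_0)-\chi d+\tfrac12d^2.$$
If $\chi>0$, then $g-d=k+\chi_0\ge|g_0|$. Hence $\chi(g\pm g_0)\ge\chi d$ in all cases. In particular $\Psi(g)\ge\frac12d^2$.

Now use the identity
$$2g(1+g_0^2)+(g-g_0)(g^2+2gg_0-1)=(g+g_0)(1+g^2).$$
Since $g$ and $g_0$ are bounded, it gives
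$$Z=\chi(g+g_0)(1+g^2)+(g^2+2gg_0-1)\bigl(\tfrac12d^2-\chi d\bigr)\ge-A(\chi^2+\chi_0^2).$$
As $\rho$ is bounded, there is a constant $A_1$, independent of $t$, such that
$$-\int_0^\pi R\le-\frac\eta2\int_0^\pi\frac{d^2}{\sin^2s}+A_1\int_0^\pi\chi^2+A_1\chi_0^2.\tag{11}$$

*Step 3: absorbing $\chi_0$.* For any $\beta\in(0,1)$,
$$\chi_0^2\le\frac2\beta\int_0^\beta(\chi^2+d^2)\le\frac2\beta\int_0^\pi\chi^2+2\beta\int_0^\pi\frac{d^2}{\sin^2s}.$$
Fix $\beta$ with $2A_1\beta\le\eta/2$. Then (10) and (11) give $\lim_{\delta\to0}\mathcal E_\delta'\le A\mathcal E$ for almost every $t$. By dominated convergence, $\mathcal E(t)\le A\int_0^t\mathcal E$. Gronwall's inequality gives $\mathcal E\equiv0$. ∎

**Lemma 6.** *If $u_0\in\Omega$ and $E(u_0)>0$, there is $u\in\Omega$ with $V(u)<V(u_0)$ and $E(u)\ge E(u_0)$.*

*Proof.* Work in the chart at $u_0$.

*A descending segment.* By (4) and Lemma 4, $\|\psi\|_\infty\le A|q|$ for regular $\alpha$ near $0$. By Lemma 3, $|q|$ is therefore bounded below there. Taking a limit of gradients, we find a subgradient $p_0\ne c(0)$ of $h$ at $0$.

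By Fubini's theorem, we can choose $b$ with $b\cdot(p_0-c(0))>0$ such that almost every point of the ray $\mathbb R_+b$ is regular. On this ray $b\cdot p\ge b\cdot p_0$, by convexity. So for small $T$, the quantity $b\cdot q$ is bounded below by a positive constant on $[0,Tb]$. By (2), $V(Tb)<V(0)$.

It remains to show that $E(0)\le E(Tb)$. We traverse the segment backwards, setting $\alpha(t)=(T-t)b$.

*A moving frame.* For $M\in GL_2(\mathbb R)$ there is a unique matrix $\beta=\beta(t,M)$ such that
$$\beta^{\mathsf T}q=b,\qquad M^{\mathsf T}\beta M=\lambda I+\mu J\quad\text{for some }\lambda,\mu\in\mathbb R.$$
Indeed, these conditions say that $(\lambda I-\mu J)M^{-1}q=M^{\mathsf T}b$, and $q\ne0$.

Choose $M(0)$ realizing $E(Tb)$, in a compact set independent of $T$, and solve
$$\dot M=Dc\,\beta M.$$
The right side is measurable in $t$. It is uniformly bounded and Lipschitz in $M$ on compact subsets of $GL_2(\mathbb R)$. For small $T$ there is therefore a Lipschitz solution on $[0,T]$.

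Let $\widetilde N(t,y)=N(\alpha(t),M(t)y)$, and let $r=e^{f(t,\theta)}$ be its unit circle. Let $(\varepsilon,\theta_0)$ be the polar coordinates of $M^{-1}q$, and define $g,s,\rho$ as in Lemma 5. On the unit circle, with $x=My$, equations (4) give
$$\begin{aligned}\partial_t\widetilde N&=-b\cdot(\psi q-\omega x)+(\psi x-\omega q)\cdot\beta x\\&=\psi\,(x\cdot\beta x-q\cdot\beta q)=\lambda\psi\,(r^2-\varepsilon^2).\end{aligned}$$
Here $\lambda\varepsilon^2=b\cdot q>0$. Thus
$$f_t=\lambda\psi r^2(\rho-1),\qquad\lambda\psi\ge0.\tag{12}$$

*The hypotheses of Lemma 5.* In the polar frame, $\nabla_y\widetilde N=(e_r-ge_\theta)/r$. Equation (5), written in the $y$-coordinates, reads
$$\lambda\psi\,r\sin s=\nabla_y\widetilde N\cdot\tilde v$$
for a bounded vector $\tilde v(t)$. If $\tilde v=0$, then $f_t=0$ a.e.

Otherwise, Lemma 2 shows that $g$ has a limit $g_0$ at $\theta_0$, and that $\tilde v=\kappa\,(g_0e_r+e_\theta)|_{\theta_0}$ with $\kappa$ bounded. By convexity, $\nabla_y\widetilde N\cdot\tilde v/\kappa$ is nonnegative and not identically zero on $0<s<\pi$. Since $\lambda\psi\ge0$, we get $\kappa>0$. Expanding the scalar product gives
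$$\lambda\psi r^2=\kappa\bigl[1+gg_0-(g-g_0)\cot s\bigr].$$
Together with (12), this is (7). Boundedness of $\psi$ gives $g-g_0=O(s)$. Finally,
$$\sqrt\rho\,|\cos s+g\sin s|=|\xi\cdot q|\le N(\alpha,q)\le1-\eta,$$
which implies (8).

Lemma 5 now yields $E(0)\le\|g(T,\cdot)\|_\infty\le\|g(0,\cdot)\|_\infty=E(Tb)$. ∎

**Lemma 7.** *If $u_0\in\partial\Omega$ and $E(u_0)>0$, there are $u\in\Omega$ arbitrarily close to $u_0$ with $V(u)<V(u_0)$.*

*Proof.* In the chart at $u_0$ we have $h(0)=0$ and $c(0)=0$, by Lemma 3. For small $R$ let $h_R=\max_{|\alpha|\le R}h$. This is positive because $u_0\in\partial\Omega$. Convexity gives $|h|\le h_R$ on this disc, and hence
$$|p(\alpha)|\le\frac{2h_R}{R-|\alpha|}.$$
Choose a unit vector $b$ with $h(Rb)>h_R/2$ such that almost every point of $[0,Rb]$ is regular.

On this segment $|Dc|\le A(|c|+|p|)$, by Lemma 4. Gronwall's inequality gives
$$|c(tb)|\le Ah_R\log\frac R{R-t},\qquad\text{so}\qquad\int_0^R|c(tb)|\,dt\le ARh_R.$$
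Also $|B_{tb}|=|B_0|+O(R)$, and the convex function $h(tb)$ has variation at most $3h_R$ on $[0,R]$. By (2),
$$V(Rb)-V(0)=\int_0^R|B_{tb}|\;b\cdot(c-p)\,dt=-|B_0|\,h(Rb)+O(Rh_R).$$
This is negative for small $R$. Since $h(Rb)>0$, the corresponding direction lies in $\Omega$. ∎

## 4. Proof of Theorem A

**Every section $K_u$ with $u\in\Omega$ is an ellipse.** Suppose $u_1\in\Omega$ and $E(u_1)>0$. Let $u_0$ minimize $V$ on the compact set
$$\{u\in\overline\Omega:E(u)\ge E(u_1)\}.$$
By Lemma 6, $u_0\in\partial\Omega$. So we are in the second case of Lemma 3, and $V(u_1)\ge V(u_0)=V_0$.

This argument shows that $V\ge V_0$ at every point of $\Omega$ where $E>0$. But Lemma 7 at $u_0$, together with continuity of $E$, gives a point of $\Omega$ where $E>0$ and $V<V_0$. This is a contradiction.

**These ellipses cover $\partial K$.** This is clear if $\Omega=S^2$, so suppose $\Omega=\{h>0\}$. Let $P\in\partial K$ have outer normal $\nu$. The closed convex cone $\{u:u\cdot P\ge h(u)\}$ contains no line, so it is the convex hull of its boundary. It contains $\nu$, and $\nu\cdot P>0$. Hence some $u$ on its boundary satisfies $h(u)=u\cdot P>0$, as required.

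**They lie on one quadric.** This step is classical; compare [BG]. By (1), each point of $\Omega$ has an open neighbourhood $U\subset\Omega$ such that any two distinct planes $H_u$ with $u\in U$ meet in a line through $\operatorname{int}K$.

Choose three of these planes meeting in a single interior point of $K$. For example, take the parameters $\alpha$, $\alpha+\delta e_1$, $\alpha+\delta e_2$, with $\alpha$ regular and $\delta$ small. Use them as coordinate planes, and normalize the equations of their three ellipses to have constant term $1$. The equations agree on the coordinate axes, so they are restrictions of one quadratic polynomial $Q$.

For a dense set of $u\in U$, the plane $H_u$ avoids the six points of $\partial K$ on the axes. Its ellipse then meets the three chosen ellipses in six distinct points, so $Q$ vanishes on it by Bézout's theorem. By continuity, $Q$ vanishes on $\partial K_u$ for all $u\in U$.

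The union of these curves is open in $\partial K$, because for $P\notin L$ the function $u\mapsto u\cdot P-h(u)$ changes sign near each of its zeros. An open piece of a strictly convex surface lies on at most one quadric. Since $\Omega$ is connected, the same quadric serves for every $U$. It therefore contains $\partial K$. The only quadric containing a closed convex surface is an ellipsoid. ∎

## 5. Proof of Theorem B

### Dual coordinates

Put $m=n-1\ge2$. Choose affine coordinates $(\alpha,t)\in\mathbb R^m\times\mathbb R$ in which $S$ is a graph $t=h(\alpha)$ and the tangent hyperplanes of $U_\pm$ are not vertical. Give the hyperplane $t=z+\alpha\cdot X$ the coordinates $(X,z)$.

Hyperplanes through $y=(\alpha,h(\alpha))$ are parametrized by their slope $X$, with
$$z=z(\alpha,X):=h(\alpha)-\alpha\cdot X.$$
The slope of $T_yS$ is $p=\nabla h(\alpha)$, and $\nabla_\alpha z=p-X$.

We use $p$ as the coordinate on $S$. Then $G=\partial\alpha/\partial p$ is the Hessian of the Legendre transform of $h$. We regard it also as a symmetric bilinear form. For functions of $(p,x)$, we write $\partial_v$ and $D_v$ for the derivatives along $v$ in $p$ and in $x$ respectively.

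Let $(\lambda,1+p\cdot\lambda)$ span $\Lambda_y$, and put $\ell=\lambda\cdot x$. The covector $\zeta=dt-(p+x)\cdot d\alpha$ takes the value $1-\ell$ on this vector. So reflection sends $\zeta$ to $\zeta-2(1-\ell)(dt-p\cdot d\alpha)$. It follows that $R_y$ acts on slopes by
$$p+\frac xN\longmapsto p+\frac x{2\ell-N}.\tag{13}$$

Near a non-asymptotic tangent line, the tangent cone from $y$ to $U_\pm$ is a smooth hypersurface away from its vertex. Its tangent hyperplanes are tangent to $U_\pm$. So $R_y$ sends tangent hyperplanes of $U_+$ through $y$ to tangent hyperplanes of $U_-$.

The dual hypersurfaces $U_\pm^*$ are smooth. The pencil spanned by $T_{y_0}S$ and $T_{a_\pm}U_\pm$ is transverse to $U_\pm^*$, since $a_\pm\notin T_{y_0}S$. Thus the tangent hyperplanes of $U_\pm$ through $y$ have slopes $p+x/N_\pm(p,x)$. Here $N_\pm$ are smooth, nonvanishing and homogeneous of degree one on a connected open cone of vectors $x$. By (13),
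$$N_\pm=\ell\pm N$$
for some function $N$.

We claim that
$$\partial_vN_\pm=N_\pm D_vN_\pm\qquad\text{whenever }G(v,x)=0.\tag{14}$$
Substitute $z(\alpha,X)$ into a defining function of $U_\pm^*$. At $X=p+x/N_\pm$, the $p$-derivative of the result along $v$ vanishes, because $Gv\cdot(p-X)=0$. Its $X$-gradient therefore annihilates $\partial_v(p+x/N_\pm)$. It also annihilates $D_v(x/N_\pm)$, but by transversality it does not annihilate $x$. Now (14) follows from
$$\partial_v\Bigl(p+\frac x{N_\pm}\Bigr)-N_\pm D_v\Bigl(\frac x{N_\pm}\Bigr)=\frac{N_\pm D_vN_\pm-\partial_vN_\pm}{N_\pm^2}\,x.$$

Put $Y=N^2$. Adding and subtracting the two equations (14) gives, for $G(v,x)=0$,
$$\partial_v\ell=\tfrac12D_v(Y+\ell^2),\tag{15}$$
$$\partial_vY=\ell\,D_vY+2(\lambda\cdot v)Y.\tag{16}$$
Let $B=\partial\lambda/\partial p$, and define
$$W=Y+\ell^2-x\cdot Bx,\qquad\Theta(x,v)=x\cdot Bv-v\cdot Bx,\qquad\varrho=G(x,x).$$
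Then (15) becomes
$$D_vW=\Theta(x,v)\qquad\text{whenever }G(v,x)=0.\tag{17}$$

### The form $\lambda\cdot dp$ is closed

This is Fierobe's $L$-symmetry condition. It means that $\Theta=0$.

Suppose first that $m\ge3$. By (17), the one-form $\Theta(x,dx)$ is closed on open pieces of the level sets of $\varrho$. So $\Theta$ vanishes on an open set of hyperplanes. It therefore vanishes on an open set of pairs of vectors, and so it is zero.

Now let $m=2$, and write $\Theta(x,v)=\omega(p)\sqrt{|\det G|}\det(x,v)$. On a small cone where $\varrho\ne0$, let $\theta(p,x)$ be the circular or hyperbolic angle of $x$ with respect to $G$, so that
$$D_v\theta=\frac{\sqrt{|\det G|}\,\det(x,v)}{\varrho}.$$
This angle is the argument of a complex linear form in $x$, or half the logarithm of a ratio of real linear forms. Its first derivatives in $p$ and $x$ are rational in $x$, but $\theta$ itself is not.

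By (17) and homogeneity, $W=\varrho\,(\omega\theta+k(p))$. So $Y-\omega\varrho\theta$ is a quadratic form in $x$. Substitute this into (16) with $v=JGx$, and compare the coefficients of $\theta$. Since $D_v\varrho=0$, we get
$$\partial_v(\omega\varrho)=2(\lambda\cdot v)\,\omega\varrho.$$

Suppose $\omega\ne0$ on an open set. There put $\mu=2\lambda\cdot dp-d\log|\omega|$. Let $T=\partial G/\partial p$, which is a symmetric trilinear form. The last equation says that $T(v,x,x)=\mu(v)\varrho$ whenever $G(v,x)=0$.

It follows that the cubic form $T(x,x,x)-3\mu(x)\varrho$ is constant along the level curves of $\varrho$. By homogeneity it is locally a constant multiple of $|\varrho|^{3/2}$. That function is not a polynomial, since $G$ is nondegenerate. Hence $T(x,x,x)=3\mu(x)\varrho$.

Polarizing and taking the trace with respect to $G$ gives $d\log|\det G|=4\mu$. So $\mu$ is closed, and therefore $\lambda\cdot dp$ is closed. This means $\omega=0$, a contradiction.

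### Construction of the quadric

We can now write $\lambda\cdot dp=d\varphi$. By (17), $\nabla_xW=2k\,Gx$ for a smooth function $k$. By homogeneity, $k$ is locally constant in $x$ where $\varrho\ne0$, and so it is independent of $x$. Thus $Y$ is a quadratic form in $x$. Equations (15) and (16) then extend to all $x$ as polynomial identities.

Put
$$F=Y-(1-\ell)^2,\qquad\text{evaluated at }x=X-p.$$
This polynomial in $X$ vanishes at the slopes of the tangent hyperplanes of $U_\pm$ through $y$. If $G(v,x)=0$, then by (15) and (16) its derivative along $v$ at fixed $X$ is
$$\partial_vY-D_vY+2(1-\ell)(\partial_v\ell-\lambda\cdot v)=2(\lambda\cdot v)F.$$
Hence $F_0=e^{-2\varphi}F$, as a function of $(\alpha,X)$, satisfies $d_\alpha F_0\wedge d_\alpha z=0$.

*Any smooth function with this property that is polynomial of degree at most $j$ in $X$ is a polynomial of degree at most $j$ in $(X,z)$.* Indeed, the components of $\nabla_\alpha z=p-X$ are coprime, since $m\ge2$. So $d_\alpha F_0=F_1\,d_\alpha z$, where $F_1$ is polynomial of degree at most $j-1$ in $X$, and $F_1=0$ if $j=0$. Differentiating gives $d_\alpha F_1\wedge d_\alpha z=0$. By induction, $F_1=Q_1(X,z)$ for a polynomial $Q_1$ of degree at most $j-1$. Then $F_0-\int_0^zQ_1(X,s)\,ds$ is independent of $\alpha$, which proves the assertion.

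So $F_0=Q(X,z)$ for a fixed polynomial $Q$ of degree at most two. It vanishes on $U_+^*$ and $U_-^*$, and
$$Q=-e^{-2\varphi}\ne0\qquad\text{at the hyperplane }T_yS.\tag{18}$$
The projective quadric $Q=0$ is nondegenerate, because $U_+^*$ has nondegenerate second fundamental form. Its dual quadric $\mathcal Q$ contains $U_+$ and $U_-$.

By the formula for $F$, the hyperplanes through $y$ conjugate to $T_yS$ are those with $\ell=1$. These are exactly the hyperplanes containing $\Lambda_y$. Hence $\Lambda_y$ contains the pole of $T_yS$.

Finally, suppose two local caustics give different quadrics. Their polynomials $Q$ and $Q'$ satisfy (18) with the same $\varphi$. So the nonzero polynomial $Q-Q'$ vanishes on the dual hypersurface of $S$. As before, it defines a nondegenerate quadric, whose dual contains $S$. ∎

## 6. Convex caustics

### Proof of Theorem C

Let $\Gamma$ be a convex caustic and let $y_0\in\partial\mathcal T$. Choose coordinates in which the vertical line through $y_0$ meets $\operatorname{int}\Gamma$, and $\partial\mathcal T$ is locally the graph of a strictly convex $C^1$ function $h$. We keep the notation of §5.

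For $y$ near $y_0$, the slopes of the supporting hyperplanes of $\Gamma$ through $y$ form the boundary of the convex body
$$B_\alpha=\{X:h_\Gamma(X,-1)+z(\alpha,X)\le0\},$$
where $h_\Gamma$ is the support function of $\Gamma$. The defining inequality is strict at $X=p$. Let $N_+(p,\cdot)$ be the gauge of $B_\alpha-p$, and put $N_-(p,x)=-N_+(p,-x)$.

The reflection $R_y$ permutes the supporting hyperplanes through $y$. The map (13) cannot fix both of the slopes $p+x/N_\pm$, so it exchanges them. Thus $N_++N_-=2\ell$ again. In particular, $\lambda$ is a locally Lipschitz function of the pair $(\alpha,p)$.

The map $\alpha\mapsto p$ is a homeomorphism onto an open set, and its inverse is the gradient of a convex function. By Alexandrov's theorem, the inverse has a symmetric derivative $G\ge0$ at almost every $p$. At these points $\lambda$ is pointwise Lipschitz in $p$. By Stepanov's theorem it is differentiable almost everywhere. Fix a $p$ at which both derivatives exist.

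Equation (14) holds wherever $N_\pm(p,\cdot)$ is differentiable. To see this for $N_+$, replace $p$ by $p+sv$, where $G(v,x)=0$. At points $X$ within $O(s)$ of $p+x/N_+$, the function $z(\alpha,X)$ changes by $o(s)$. So the new boundary point is within $o(s)$ of the old boundary:
$$N_+\Bigl(p,\;sv+\frac{x}{N_+(p+sv,x)}\Bigr)=1+o(s).$$
Expanding gives (14) for $N_+$. Replacing $x$ by $-x$ gives it for $N_-$.

Hence (17) holds for almost every $x$. The function $W$ is now defined on all of $\mathbb R^m$. It is even, locally Lipschitz and homogeneous of degree two.

We claim that $W$ is a quadratic form. By continuity and the parallelogram law, it suffices to check this on almost every two-dimensional subspace. So assume $m=2$.

- If $G$ is positive definite, integrate (17) around the ellipse $\varrho=1$. This gives $\Theta=0$, and then $W=k\varrho$.
- Otherwise choose coordinates with $Ge_2=0$. Then (17) gives $\partial W/\partial x_2=\omega x_1$ for a constant $\omega$. By evenness and homogeneity, $W=\omega x_1x_2+kx_1^2$.

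Thus $Y$ is a quadratic form. The boundary of $B_\alpha-p$ lies in the quadric $Y=(1-\ell)^2$, so $B_\alpha$ is an ellipsoid. This holds for a dense set of $y\in\partial\mathcal T$.

Take polars about an interior point of $\Gamma$. The sections of $\Gamma^\circ$ by the supporting hyperplanes of $\mathcal T^\circ\subset\operatorname{int}\Gamma^\circ$ are projective images of the bodies $B_\alpha$. A dense set of them are ellipsoids, so all of them are centrally symmetric. By Theorem A, $\Gamma^\circ$ is an ellipsoid, and therefore so is $\Gamma$. ∎

### Proof of Proposition D

We use a ping-pong argument and the cyclic products familiar from Vinberg's theory of reflection groups [V].

Let $e_0,\dots,e_n$ be the standard basis of $\mathbb R^{n+1}$. Define linear forms by $\lambda_i(e_j)=a_{ij}$, where $a_{ii}=1$, $a_{01}=6$, and all other entries equal $5$. Put
$$\sigma_ix=2\lambda_i(x)e_i-x,\qquad P_i=\Bigl\{x:\ x_i\ge3\sum_{k\ne i}|x_k|\Bigr\}.$$
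Each $\sigma_i$ is an involution fixing $e_i$.

If $j\ne i$, $x\in P_j$ and $x_j=1$, then $\lambda_i(x)\ge3$. So $(\sigma_ix)_i\ge17/3$, while the absolute values of the other coordinates of $\sigma_ix$ sum to at most $4/3$. Hence $\sigma_iP_j\subset P_i$.

It follows that the orbits of the $e_j$ under the group generated by the $\sigma_i$ lie in $\bigcup_iP_i$. On this union, $\sum_kx_k\ge\frac12\sum_k|x_k|$. The closed convex cone $\mathcal K$ generated by the orbits is therefore invariant and contains no line. It contains the positive orthant. If $x$ is a positive vector, then $x+\sigma_ix=2\lambda_i(x)e_i$ is interior to $\mathcal K$. So every $e_i$ is interior to $\mathcal K$.

Projectivize the dual cone of $\mathcal K$. This gives a convex body $\Gamma$ in the interior of the simplex $\{[\zeta]:\zeta(e_i)\ge0\text{ for all }i\}$. The transpose of $\sigma_i$ induces a projective involution preserving $\Gamma$. It fixes the $i$th facet pointwise and fixes the interior point $[\lambda_i]$.

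Equip this facet with the lines through $[\lambda_i]$. Then $\Gamma$ is a caustic. From each point of the closed facet, the tangent cone to $\Gamma$ has centrally symmetric sections parallel to the facet.

If $\Gamma$ were an ellipsoid, the $\sigma_i$ would preserve a Lorentzian form $\langle\,,\rangle$ defining $\mathcal K$. Then $a_{ij}=\langle e_i,e_j\rangle/\langle e_i,e_i\rangle$, and so $a_{01}a_{12}a_{20}=a_{02}a_{21}a_{10}$. But these products are $150$ and $125$. ∎
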